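# Global well-posedness, Gibbs equilibrium and collapse for the one-dimensional Navier–Stokes–Korteweg equations with thermal noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Landau–Lifshitz equations of fluctuating hydrodynamics for a one-dimensional isothermal compressible fluid with capillarity. The random stress is a space-time white noise whose amplitude is fixed by the fluctuation–dissipation relation, so the system is quasilinear and its viscous stress is not classically defined. Using the Bresch–Desjardins effective velocity and a modified relative entropy, we prove that every Hölder initial state generates a unique solution, with no cut-off and no renormalization. Either all solutions are almost surely global and converge in total variation to the Gibbs measure, or all of them almost surely reach infinite density in finite time. For viscosity $\rho^\alpha$ and pressure $\rho^\gamma$, the first alternative holds if $\gamma>3$ or $\alpha>2$, and the second if $\gamma<3$ and $\alpha<2$.

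## 1. Introduction

We study an isothermal viscous fluid with capillarity, subject to the random stress of Landau and Lifshitz [19]. In the mass coordinate $y\in\mathbb T=\mathbb R/\mathbb Z$ the equations are

$$
\begin{cases}
\partial_t v=\partial_y u,\\
\mathrm du+\partial_y p(v)\,\mathrm dt=\big[\partial_y(m(v)\partial_y u)-\kappa\,\partial_y^3v\big]\mathrm dt+\partial_y\big(\sigma(v)\,\mathrm dW\big).
\end{cases}\tag{1.1}
$$

Here $v=1/\rho$ is the specific volume, $u$ is the velocity, $p$ is the pressure and $\dot W$ is space-time white noise. The viscosity $\mu(\rho)$ and the temperature $\Theta>0$ enter through

$$
m(v)=\frac{\mu(1/v)}{v},\qquad \sigma(v)=\sqrt{2\Theta\, m(v)}.
$$

The second identity is the fluctuation–dissipation relation. The capillarity $\kappa>0$ is constant in the mass coordinate, as in Slemrod's model [26]. In Eulerian variables this is the Korteweg tensor with $k(\rho)=\kappa\rho^{-5}$. We normalize $\int v=1$ and $\int u=0$, and we assume

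$$
m,p\in C^1(0,\infty),\qquad m>0,\qquad p\ge0\ \text{ near } v=0,\qquad \sup_{v\ge1}p(v)<\infty. \tag{H}
$$

The pressure need not be monotone. The main examples are the power laws

$$
\mu=\bar\mu\rho^\alpha,\quad p=A\rho^\gamma,\qquad \alpha\ge0,\quad\gamma\ge1,\quad \bar\mu,A>0. \tag{1.2}
$$

Fluctuating Korteweg models are used to simulate interfaces and nucleation [5, 12]. Their expected equilibrium has the formal density $e^{-H/\Theta}$, where

$$
H=\int_{\mathbb T}\Big(\frac{u^2}2+\frac\kappa2|\partial_yv|^2+e(v)\Big)dy,\qquad e(v)=-\int_1^vp .
$$

Under this measure $v$ has Brownian regularity and $u$ is a white noise. Thus $m(v)\partial_yu$ is a product of factors of regularity below $\frac12$ and $-\frac32$, and it is undefined even for constant viscosity. To our knowledge, it has been open whether a nonlinear compressible system of this kind defines a dynamics at all, and whether that dynamics reaches thermal equilibrium.

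Our starting point is the effective velocity

$$
V=u-\partial_yM(v),\qquad M(v)=\int_1^vm .
$$

Let $\Pi$ denote subtraction of the mean. Write $u=\partial_yG$ and $V=\partial_yq$ with mean-zero potentials, so that $q=G-\Pi M(v)$. Since $m(v)\partial_yu=\partial_tM(v)$, system (1.1) becomes

$$
\begin{cases}
\partial_tv=\partial_y^2\big(q+M(v)\big),\\
\mathrm dq=-\big[\kappa\,\partial_y^2v+\Pi p(v)\big]\mathrm dt+\Pi\big(\sigma(v)\,\mathrm dW\big),
\end{cases}\tag{1.3}
$$

which contains no singular product. Fix $\theta\in(0,\frac12)$ and let $\mathcal C^\theta$ be the closure of the smooth functions in $C^\theta(\mathbb T)$. The phase space is

$$
\mathcal X=\Big\{z=(v,q)\in\mathcal C^\theta\times\mathcal C^\theta:\ \int v=1,\ \int q=0,\ v>0\Big\}.
$$

Let $B,B'$ be independent Brownian bridges, and let $\Gamma$ be the law of $(v,G)=(1+\sqrt{\Theta/\kappa}\,\Pi B,\ \sqrt\Theta\,\Pi B')$. Set

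$$
f(v)=\mathbf 1_{\{\min v>0\}}\exp\Big(-\frac1\Theta\int_{\mathbb T}e(v)\,dy\Big).
$$

The *Gibbs measure* $\nu$ is the law of $(v,G-\Pi M(v))$ under the normalized measure $f\,\Gamma$. Our results are the following.

**Theorem 1.1.** *Assume* (H). *For every $z\in\mathcal X$, system* (1.3) *has a pathwise unique maximal solution, with lifetime $\tau>0$. Almost surely, $v$ is bounded on $[0,\tau\wedge T)\times\mathbb T$ for every $T$, and $\inf v=0$ if $\tau<\infty$. Exactly one of the following alternatives holds.*

*(1) For every initial state, $\tau=\infty$ almost surely. In this case the Markov semigroup $\mathcal P_t$ is strong Feller, $\nu$ is its only invariant probability measure, and*

$$
\lim_{t\to\infty}d_{TV}\big(\mathcal P_t(z,\cdot),\nu\big)=0\qquad\text{for every }z\in\mathcal X .
$$

*Moreover, the particle chain* (2.5), *started from its Gibbs measure, converges in law to the stationary solution.*

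*(2) For every initial state, $\tau<\infty$ almost surely.*

**Theorem 1.2.** *For the power laws* (1.2), *alternative* (1) *holds if $\gamma>3$ or $\alpha>2$, and alternative* (2) *holds if $\gamma<3$ and $\alpha<2$. Alternative* (1) *also holds for all $m,p$ satisfying* (H) *with $p(v)\ge cv^{-\gamma}$ near $0$, for some $c>0$ and $\gamma>3$.*

**Remark 1.3.** The last assertion covers constant viscosity and non-monotone pressures with a stiff core. By contrast, the ideal gas with constant viscosity ($\gamma=1$, $\alpha=0$) collapses at every positive temperature. Vacuum never forms.

### 1.1. Comparisons with previous results

Donatelli, Pescatore and Spirito [8] construct invariant measures for the one-dimensional Navier–Stokes–Korteweg equations driven by a body force with $H^2$ regularity in space. They build on the work of Coti Zelati, Glatt-Holtz and Trivisa [6] without capillarity. Both papers leave uniqueness of the invariant measure open, and their entropy estimates require a finite rate of energy input. For (1.1) this rate is infinite.

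The method of [8] combines the Bresch–Desjardins velocity [4], a skew-symmetric cancellation of the capillary terms, and a mixed term in the energy that restores the missing dissipation. Stability is then proved in a metric weaker than that of the phase space. We use the same ingredients at negative regularity, with three changes.

- We apply them to the difference of two solutions in $\dot H^{-1}\times\dot H^{-1}$. At this level only the monotonicity of $M$ matters, and the coercivity condition of [8] on the exponents is not needed.
- Our modified energy depends on a frequency $\lambda$, and its mixed term changes sign at that frequency. A feedback in the momentum equation then contracts at a rate proportional to $\lambda$. Letting $\lambda\to\infty$ couples two solutions in finite time.
- Pointwise bounds on the density come from the Gibbs measure. The coupling transfers them to every initial state.

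Several other ideas are borrowed. The potential $q$ is the variable of Andrews [1] and Pego [24]. Scalar quasilinear equations in divergence form with rough noise are treated in [7, 23], and coupling by change of measure for monotone equations is due to Wang [28]. Globalizing with an invariant measure goes back to Bourgain [2], and passing to all data through the strong Feller property appears in Hairer and Mattingly [16]. The exponent $3$ is the threshold of Mueller and Pardoux [21, 22] for the heat equation with singular drift. Our proof of collapse detects a boundary term of the kind computed by Zambotti [29].

### 1.2. Open problems

We do not decide between the two alternatives when $\gamma=3$, $\alpha\le2$, or when $\alpha=2$, $\gamma\le3$. We obtain no rate of convergence, and we do not continue solutions past collapse. If $\kappa$ depends on $v$, the stress contains $\kappa'(v)|\partial_yv|^2$, which the effective velocity does not remove. That case and the non-isothermal system are outside the present method.

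### 1.3. State of the art for fluids with thermal noise

The theory of stochastically forced compressible fluids [3, 6, 8, 25] concerns noises that are regular in space. Thermal noise has been studied for incompressible models in [14, 15]. For the Dean–Kawasaki equation, white noise leads to ill-posedness or triviality [17], while correlated noise admits a solution theory [11]. The general theory of quasilinear singular equations [13] is local in time and involves counterterms. Lagrangian discretizations similar to (2.5) appear in the physics literature [9]. If $m$ is constant, (1.1) is semilinear, but this requires a viscosity proportional to $1/\rho$.

**Organization of the paper.** Section 2 introduces solutions, a truncated system and the particle chain. Section 3 contains stationary and pathwise estimates. Section 4 develops the relative entropy and the coupling. Section 5 constructs the Markov semigroup and proves both theorems.

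## 2. Stochastic setting and notion of solution

**Notation and conventions.** The norm and scalar product of $L^2(\mathbb T)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. We write $L=-\partial_y^2$ on mean-zero distributions. The norm $\|\cdot\|_{\theta,T}$ is the $\theta$-Hölder norm on $[0,T]\times\mathbb T$ for the distance $|t-t'|^{1/2}+|y-y'|$. The distance $d_{TV}$ is the supremum of the difference of two measures over events. Constants $C,c>0$ may depend on $m,p,\kappa,\Theta$ and on fixed exponents and time horizons. Dependence on the truncation level $R$ is indicated.

### 2.1. Stochastic setting

Let $W$ be a cylindrical Wiener process on $L^2(\mathbb T)$, defined on a stochastic basis satisfying the usual conditions.

**Definition 2.1.** A solution on $[0,\tau)$, with $\tau$ a predictable stopping time, is an adapted pair $(v,q)$ that is almost surely continuous on $[0,\tau)\times\mathbb T$, with $v>0$, $\int v=1$ and $\int q=0$. For every smooth mean-zero $\phi$ it must satisfy

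$$
\mathrm d\langle v,\phi\rangle=\langle q+M(v),\phi''\rangle\mathrm dt,\qquad
\mathrm d\langle q,\phi\rangle=-\big[\kappa\langle v,\phi''\rangle+\langle p(v),\phi\rangle\big]\mathrm dt+\langle\sigma(v)\phi,\mathrm dW\rangle .
$$

Set $u=\partial_y(q+M(v))$, and let $(v^\varepsilon,u^\varepsilon)$ be any spatial mollification. Then $m(v^\varepsilon)\partial_yu^\varepsilon=\partial_tM(v^\varepsilon)\to\partial_tM(v)$ in distributions. So the viscous stress exists as a limit without counterterms, and (1.1) holds.

### 2.2. The truncated system

Let $R\ge2$ be an integer so large that $p\ge0$ on $(0,1/R]$. With $[v]_R=\min\{\max\{v,1/R\},R\}$, define for $v\in\mathbb R$

$$
m_R(v)=m([v]_R),\qquad \sigma_R=\sqrt{2\Theta m_R},\qquad p_R(v)=p([v]_R)+\Lambda_R\min\{(R^{-1}-v)_+,1\}.
$$

These functions are bounded and Lipschitz, and $m_R$ is bounded away from zero. Define $M_R,e_R$ as before from $m_R,p_R$, and put $f_R=\exp(-\Theta^{-1}\int e_R(v))$. The *truncated system* is (1.3) with these coefficients and no sign condition on $v$.

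By (H), $e_R(v)\ge-C(1+|v|)$ uniformly in $R$ and $\Lambda_R\ge0$. Also $f_R=f$ on $\{1/R\le v\le R\}$. Therefore

$$
f,\ f_R\le Ce^{C\|v\|_{L^1}},\qquad \int f_R\,d\Gamma\ge c. \tag{2.1}
$$

By dominated convergence we can fix $\Lambda_R$ so large that

$$
\int_{\{\min v<1/R\}}f_R\,d\Gamma\le e^{-R}. \tag{2.2}
$$

It follows that

$$
f_R\to f\quad\text{in }L^1(\Gamma). \tag{2.3}
$$

Let $\nu_R$ be the law of $(v,G-\Pi M_R(v))$ under the normalized measure $f_R\Gamma$. Then

$$
\nu_R\text{ and }\nu\text{ are proportional on }\{1/R\le v\le R\},\qquad d_{TV}(\nu_R,\nu)\to0. \tag{2.4}
$$

The set $\mathcal X$ is convex and open in a separable affine Banach space. The measure $\Gamma$ has full support, $f>0$ on $\{v>0\}$, and $(v,G)\mapsto(v,q)$ is a homeomorphism of $\mathcal X$. Hence $\mathcal X$ is connected and $\nu$ has full support in it.

### 2.3. The particle chain

On $\mathbb T_N=N^{-1}\mathbb Z/\mathbb Z$, let $\langle\cdot,\cdot\rangle_N$ be the scalar product for the uniform probability. Let $\Delta_N$ be the discrete Laplacian, $\Pi_N$ the subtraction of the mean, and $W_N$ a standard Brownian motion for $\langle\cdot,\cdot\rangle_N$. Consider

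$$
\dot v=\Delta_NG,\qquad
\mathrm dG=\Pi_N\Big[\big(m(v)\Delta_NG-\kappa\Delta_Nv-p(v)\big)\mathrm dt+\sigma(v)\,\mathrm dW_N\Big], \tag{2.5}
$$

with $\langle v,1\rangle_N=1$ and $\langle G,1\rangle_N=0$. This describes $N$ particles with gaps $v_j/N$ and velocities $N(G_{j+1}-G_j)$. The chain is killed if it leaves every compact subset of $\{v>0\}$. Its Gibbs measure $\nu^N$ is proportional to $\mathbf 1_{\{v>0\}}e^{-H_N/\Theta}$, where

$$
H_N=\tfrac12\langle G,-\Delta_NG\rangle_N+\tfrac\kappa2\langle v,-\Delta_Nv\rangle_N+\langle e(v),1\rangle_N .
$$

The truncated chain and its measure $\nu^N_R$ are defined with $m_R,p_R,\sigma_R,e_R$ and no sign condition. Lattice functions are interpolated linearly. The convergence in Theorem 1.1 is that of $(v,G)$ in $C([0,T]\times\mathbb T)$ for every $T$, and the probability of killing before $T$ tends to zero.

## 3. A priori estimates

We begin with the estimate responsible for both thresholds in Theorem 1.2.

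**Lemma 3.1.** *For all $y\in\mathbb T$ and $\varepsilon>0$,*

$$
\Gamma\big(\min v\ge0,\ v(y)\le\varepsilon\big)\le C\varepsilon^3 .
$$

*Moreover, $\Gamma(\min v=0)=0$.*

*Proof.* By translation invariance, take $y=0$. Put $a=\sqrt{\Theta/\kappa}$. On the event in question, $aB\ge-\varepsilon$ everywhere and $1-a\int B\in[0,\varepsilon]$.

Given $B$ on $[0,\frac13]\cup[\frac23,1]$, the variable $\int B$ is Gaussian with a fixed positive variance. The second condition therefore has conditional probability at most $C\varepsilon$. The pair $(B(s),B(1-s))_{s\le1/3}$ has a bounded density with respect to two independent Brownian motions. By the reflection principle, $aB\ge-\varepsilon$ on both outer intervals with probability at most $C\varepsilon^2$. This proves the inequality.

If $\min v=0$, Hölder continuity gives, for all large $n$, a point $j/n$ with $v(j/n)\le n^{-2/5}$. Together with $v\ge0$, this has probability at most $Cn^{-1/5}$, which tends to zero. ∎

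**Proposition 3.2.** *The truncated chain started from $\nu_R^N$ is stationary. Let $q=G-\Pi_NM_R(v)$. For $\theta'<\frac12$ and $n,T<\infty$, uniformly in $N$,*

$$
\mathbb E\|v\|_{\theta',T}^n\le C,\qquad \mathbb E\|q\|_{\theta',T}^n\le C_R, \tag{3.1}
$$

*where $C$ does not depend on $R$. As $N\to\infty$, the law of $(v,q)(0)$ converges weakly to $\nu_R$ in the uniform topology, and*

$$
\lim_{R\to\infty}\limsup_{N\to\infty}d_{TV}(\nu^N,\nu_R^N)=0. \tag{3.2}
$$

*Proof.* Since $v$ is differentiable in time, the chain rule gives exactly

$$
\dot v=\Delta_N(q+M_R(v)),\qquad \mathrm dq=\Pi_N\big[-(\kappa\Delta_Nv+p_R(v))\mathrm dt+\sigma_R(v)\mathrm dW_N\big]. \tag{3.3}
$$

The coefficients are globally Lipschitz, so the truncated chain is well posed. In the variables $(v,G)$, its generator is a Hamiltonian vector field for $H_N$ plus an Ornstein–Uhlenbeck operator in $G$ with friction matrix $\Pi_Nm_R(v)\Pi_N$. Each part integrates to zero against $\nu^N_R$ on smooth compactly supported functions. For a well-posed martingale problem this implies invariance, by Echeverría's theorem [10, Theorem 4.9.17].

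The Gaussian part of $\nu_R^N$ is the law of $(1+\sqrt{\Theta/\kappa}\,\Pi_NB,\sqrt\Theta\,\Pi_NB')$ on $\mathbb T_N$. Realized in this way, the weights of $\nu^N_R$ and $\nu^N$ are bounded by $Ce^{C\|B\|_\infty}$. They converge almost surely to $f_R$ and $f$, the latter because $\Gamma(\min v=0)=0$. With (2.3), this proves the weak convergence and (3.2).

The normalizing constants are bounded below uniformly in $R$ and $N$. Hence, at every time,

$$
\|v(y)-v(y')\|_{L^n(\Omega)}+\|G(y)-G(y')\|_{L^n(\Omega)}\le C|y-y'|^{1/2}. \tag{3.4}
$$

The same bound holds for $q$ with a constant $C_R$.

For time increments, fix $y\in\mathbb T_N$, let $\delta=|t-t'|\le1$ and put $\ell=\max\{\sqrt\delta,1/N\}$. Choose $\varphi\ge0$ with $\langle\varphi,1\rangle_N=1$, supported within distance $\sqrt\delta$ of $y$, such that $\varphi\le C/\ell$ and $|\Delta_N\varphi|\le C\ell^{-3}$. If $\sqrt\delta<1/N$, this is a point mass. By (3.4), in $L^n(\Omega)$,

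$$
v(y)-\langle v,\varphi\rangle_N=O(\delta^{1/4}),\qquad
\frac{d}{dt}\langle v,\varphi\rangle_N=\langle G-G(y),\Delta_N\varphi\rangle_N=O(\ell^{-3/2}).
$$

Thus $v(t,y)-v(t',y)=O(\delta^{1/4})$, uniformly in $R$ and $N$. For $q$ we use (3.3) in the same way. The pressure adds $C_R\delta$, and the martingale adds $C_R(\delta/\ell)^{1/2}\le C_R\delta^{1/4}$. Kolmogorov's criterion gives (3.1). ∎

### 3.1. Pathwise estimates

After subtracting a stochastic convolution $\zeta$, the truncated system will take the form

$$
\partial_tY=\partial_y^2\big(\Phi(Y)+(\zeta,-\zeta)\big),\qquad \Phi(Y)=\big(Y_2+M_R(Y_1),\,-\kappa Y_1\big). \tag{3.5}
$$

**Proposition 3.3.** *For all $R,K$ there are $T_0\in(0,1]$ and $K'$ with the following property. If $z=(v_0,q_0)$ has mean $(1,0)$, $\|z\|_{C^\theta}\le K$ and $\|\zeta\|_{\theta,1}\le K$, then* (3.5) *has a distributional solution with $Y(0)=z$ and $\|Y\|_{\theta,T_0}\le K'$.*

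*Proof.* We look for $Y=(1,0)+\partial_y^2\Xi$ with $\partial_t\Xi=\Phi(Y)+(\zeta,-\zeta)$ and $\Xi(0)=-L^{-1}(v_0-1,q_0)$. This reads

$$
\partial_t\Xi=J(y)\partial_y^2\Xi+F+(\mathcal R(Y),0),\qquad J=\begin{pmatrix}m_R(v_0)&1\\-\kappa&0\end{pmatrix},
$$

where $F$ is independent of $Y$, $\|F\|_{\theta,1}\le C_{R,K}$, and

$$
\mathcal R(Y)=M_R(Y_1)-M_R(v_0)-m_R(v_0)(Y_1-v_0).
$$

The matrix $J$ is Hölder continuous, with trace bounded below and determinant $\kappa$. Its eigenvalues therefore have uniformly positive real parts. The Schauder theory for Petrovskii-parabolic systems [18, Chapter VII] states that $\partial_t\Xi=J\partial_y^2\Xi+F'$ then has a unique periodic solution, and that for $T\le1$

$$
\|\partial_y^2\Xi\|_{\theta,T}\le C_{R,K}\big(\|F'\|_{\theta,T}+\|\Xi(0)\|_{C^{2+\theta}}\big).
$$

On the set $\{Y(0)=z,\ \|Y\|_{\theta,T}\le K'\}$, with $K'\ge K$, we have $|Y_1-v_0|\le K'T^{\theta/2}$. Since $m_R$ is Lipschitz, $\|\mathcal R(Y)\|_{\theta,T}\le C_RK'^2T^{\theta/2}$. Choose $K'$ large and then $T=T_0$ small. The linear solution map sends this set to itself.

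The set is convex and compact in the uniform norm. The map is continuous in that norm, by interpolation and the Schauder estimate with a smaller exponent. Schauder's fixed point theorem concludes the proof. ∎

## 4. Relative entropy and applications

Throughout this section $R$ is fixed, and constants may depend on it. We identify $(v,q)$ with $(v-1,q)$ and use the mean-zero spaces

$$
\mathsf V=\dot L^2\times\dot L^2\ \subset\ \mathsf H=\dot H^{-1}\times\dot H^{-1}\ \subset\ \mathsf V^*=\dot H^{-2}\times\dot H^{-2}.
$$

Write the truncated system as $\mathrm dz=\mathsf A(z)\mathrm dt+\mathsf B(z)\mathrm dW$. The map $\mathsf A:\mathsf V\to\mathsf V^*$ is Lipschitz, and $\mathsf B(z)$ is bounded in the Hilbert–Schmidt norm from $L^2$ to $\mathsf H$.

For $\lambda\ge1$, put $D=\lambda+L$ and $\mathsf K=(L-\lambda)D^{-2}$. For a difference $(r,s)=\tilde z-z$ we define the relative entropy

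$$
\mathcal E_\lambda(r,s)=\kappa\|L^{-1/2}r\|^2+\|L^{1/2}D^{-1}s\|^2+\eta\langle r,\mathsf Ks\rangle .
$$

Its dissipation is $\mathcal D_\lambda=r_0^2+r_1^2+s_0^2+s_1^2$, where

$$
r_0=\|r\|,\quad r_1=\sqrt\lambda\,\|L^{-1/2}r\|,\quad s_0=\|LD^{-1}s\|,\quad s_1=\sqrt\lambda\,\|L^{1/2}D^{-1}s\|.
$$

Finally, we introduce the feedback

$$
g_\lambda(r,s)=\kappa(2\lambda+\lambda^2L^{-1})r-\lambda s .
$$

Since $|\mathsf K|\le D^{-1}$ as Fourier multipliers, $\lambda|\langle r,\mathsf Ks\rangle|\le r_1s_1$. For $0<\eta\le\sqrt\kappa$ it follows that

$$
c\lambda^{-2}\|(r,s)\|_{\mathsf H}^2\le\mathcal E_\lambda\le C\|(r,s)\|^2_{\mathsf H},\qquad
\lambda\mathcal E_\lambda\le C\mathcal D_\lambda,\qquad
\|(r,s)\|_{\mathsf V}^2+\|g_\lambda\|^2\le C\lambda^6\mathcal D_\lambda. \tag{4.1}
$$

In particular, $\mathcal E_\lambda$ is the square of an equivalent Hilbert norm on $\mathsf H$. We denote its scalar product, and the induced duality between $\mathsf V$ and $\mathsf V^*$, by $(\cdot,\cdot)_\lambda$.

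**Lemma 4.1.** *There are $\eta,c>0$ and $\lambda_R\ge1$ such that, for all $\lambda\ge\lambda_R$ and $z,\tilde z\in\mathsf V$,*

$$
2\big(\tilde z-z,\ \mathsf A(\tilde z)-\mathsf A(z)+(0,g_\lambda)\big)_\lambda+\|\mathsf B(\tilde z)-\mathsf B(z)\|_{HS,\lambda}^2\le-c\,\mathcal D_\lambda. \tag{4.2}
$$

*The same holds when $p_R$ and $\sigma_R$ are replaced by zero.*

*Proof.* Let $\hat m,\hat p,\hat\sigma$ be the difference quotients of $M_R,p_R,\sigma_R$ between $v$ and $\tilde v$. They are bounded, and $0<m_0\le\hat m\le m_1$. Since $L+2\lambda+\lambda^2L^{-1}=D^2L^{-1}$, the drift in (4.2) has components

$$
\dot r=-L\big(s+\Pi(\hat mr)\big),\qquad \dot s=\kappa D^2L^{-1}r-\lambda s-\Pi(\hat pr).
$$

In the first two terms of $\mathcal E_\lambda$, the contributions $\mp2\kappa\langle r,s\rangle$ cancel:

$$
\begin{aligned}
2\kappa\langle L^{-1}r,\dot r\rangle+2\langle LD^{-2}s,\dot s\rangle
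&=-2\kappa\langle\hat mr,r\rangle-2s_1^2-2\langle LD^{-2}s,\hat pr\rangle\\
&\le-2\kappa m_0r_0^2-2s_1^2+C\lambda^{-1}r_0s_0 .
\end{aligned}
$$

For the mixed term, note that $\langle s,L\mathsf Ks\rangle=s_0^2-s_1^2$ and $\langle\mathsf Kr,D^2L^{-1}r\rangle=r_0^2-r_1^2$. Therefore

$$
\begin{aligned}
\langle\dot r,\mathsf Ks\rangle+\langle\mathsf Kr,\dot s\rangle
&\le-s_0^2+s_1^2+m_1r_0s_0+\kappa r_0^2-\kappa r_1^2+r_1s_1+C\lambda^{-1}r_0^2\\
&\le-\tfrac12s_0^2-\tfrac\kappa2r_1^2+C(r_0^2+s_1^2).
\end{aligned}
$$

The noise acts only on the second component. The Hilbert–Schmidt term equals

$$
\|\hat\sigma r\|^2\sum_{k\ne0}\frac{4\pi^2k^2}{(\lambda+4\pi^2k^2)^2}\le C\lambda^{-1/2}r_0^2 .
$$

Choose $\eta\le\sqrt\kappa$ so small that $\eta C(r_0^2+s_1^2)\le\kappa m_0r_0^2+s_1^2$. Then choose $\lambda_R$ large enough to absorb the terms containing $\lambda^{-1}$ and $\lambda^{-1/2}$. ∎

**Proposition 4.2.** *For every initial state in $\mathsf H$, the truncated system has a unique solution $z^R\in C([0,T];\mathsf H)\cap L^2(0,T;\mathsf V)$, for all $T$. Uniqueness holds up to any stopping time, and also in law. The solutions define a Markov semigroup $\mathcal P_t^R$. For given $\zeta$ and initial state, equation* (3.5) *has at most one solution in the same class.*

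*Proof.* Fix $\lambda=\lambda_R$. The feedback is bounded from $\mathsf H$ to $\dot H^{-1}$. Removing it from (4.2) therefore gives

$$
2\big(\tilde z-z,\mathsf A(\tilde z)-\mathsf A(z)\big)_\lambda+\|\mathsf B(\tilde z)-\mathsf B(z)\|^2_{HS,\lambda}\le C\|\tilde z-z\|_{\mathsf H}^2-c\|\tilde z-z\|^2_{\mathsf V}. \tag{4.3}
$$

We use the Krylov–Rozovskii theorem [20, Chapter 4]. For Lipschitz $\mathsf A$ and bounded $\mathsf B$ satisfying (4.3), it gives a unique solution in the stated class, with square integrable norms. It also gives Itô's formula for the squared norm and the Markov property. Existence and uniqueness persist with an additional adapted forcing in $L^2(\Omega\times(0,T);\mathsf V^*)$.

Itô's formula, (4.3) and Gronwall's lemma give uniqueness up to stopping times. Uniqueness in law follows from the Yamada–Watanabe theorem [20, Appendix E]. In the difference of two solutions of (3.5), $\zeta$ cancels, and (4.3) applies with $p_R=\sigma_R=0$. ∎

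The noise does not act on the continuity equation. The next result shows that it nevertheless reaches both components.

**Proposition 4.3.** *For every $t>0$, the measures $\mathcal P_t^R(z,\cdot)$, $z\in\mathsf H$, are mutually equivalent. They depend continuously on $z\in\mathsf H$ in total variation.*

*Proof.* Let $z(\cdot)$ be the solution starting from $z$, and let $z'\in\mathsf H$. Put $t_k=t(1-2^{-k})$ and $\lambda_k=4^k\lambda_R$. Construct $\tilde z$ on $[0,t)$, starting from $z'$, by adding the drift

$$
g=g_{\lambda_k}(\tilde z-z(\cdot))\quad\text{on }[t_k,t_{k+1})
$$

to the equation for $\tilde q$. By (4.2), the theorem used above applies on each of these intervals.

Let $x_k=\mathbb E\|\tilde z(t_k)-z(t_k)\|_{\mathsf H}^2$. Itô's formula, (4.1) and (4.2) give

$$
x_{k+1}\le C\lambda_k^2\,e^{-c\lambda_Rt2^k}x_k,\qquad \mathbb E\int_{t_k}^{t_{k+1}}\|g\|^2\le C\lambda_k^6x_k .
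$$

Hence $\sum_k\lambda_k^6x_k\le C_tx_0$. In particular $\tilde z(t_k)\to z(t)$ almost surely, and the cost $\mathcal C=\int_0^t\|g/\sigma_R(\tilde v)\|^2$ satisfies

$$
\mathbb E\,\mathcal C\le C_t\|z-z'\|^2_{\mathsf H}.
$$

For $n>0$, switch off the drift when the accumulated cost reaches $n$, and call the resulting process $\tilde z_n$. It solves the truncated system on $[0,t]$, driven by $W$ plus the stopped integral of $g/\sigma_R(\tilde v)$. By Girsanov's theorem and uniqueness in law, $\tilde z_n(t)$ has law $\mathcal P^R_t(z',\cdot)$ under a measure $\mathbb Q_n$ equivalent to $\mathbb P$. Pinsker's inequality gives $d_{TV}(\mathbb P,\mathbb Q_n)\le\sqrt n/2$. On $\{\mathcal C<n\}$, continuity of paths gives $\tilde z_n(t)=z(t)$.

If $\mathcal P_t^R(z',E)=0$, then $\mathbb P(z(t)\in E,\ \mathcal C<n)=0$ for every $n$, so $\mathcal P^R_t(z,E)=0$. By symmetry the two measures are equivalent. Their distance is at most $C_t\|z-z'\|^2_{\mathsf H}/n+\sqrt n/2$. Taking $n=\|z-z'\|_{\mathsf H}$ proves continuity. ∎

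## 5. Invariant measures

### 5.1. Construction of the maximal solution

**Proposition 5.1.** *The stationary truncated chain converges in law, in $C([0,T]\times\mathbb T)$, to $z^R$ with initial law $\nu_R$. This solution is stationary and satisfies* (3.1). *For all $z\in\mathsf H$ and $t>0$, the measure $\mathcal P_t^R(z,\cdot)$ is equivalent to $\nu_R$.*

*Proof.* The laws are tight by (3.1). For smooth mean-zero $\phi$, (3.3) shows that

$$
\langle q(t)-q(0),\phi\rangle_N+\int_0^t\big[\kappa\langle v,\Delta_N\phi\rangle_N+\langle p_R(v),\Pi_N\phi\rangle_N\big]ds
$$

is a martingale with bracket $\int_0^t\langle\sigma_R(v)^2,(\Pi_N\phi)^2\rangle_N\,ds$. These expressions, and the weak form of the equation for $v$, pass to uniform limits. The bounds (3.1) provide uniform integrability.

By the martingale representation theorem, every limit is a weak solution of the truncated system with initial law $\nu_R$. Proposition 4.2 identifies its law. Stationarity and (3.1) pass to the limit. The last assertion follows from Proposition 4.3 and the invariance of $\nu_R$. ∎

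The following open sets exhaust $\mathcal X$:

$$
\mathcal X_R=\{z\in\mathcal X:\ \|z\|_{C^\theta}<R,\ 2/R<v<R/2\}.
$$

**Proposition 5.2.** *For $z\in\mathcal X$, the solution $z^R$ is almost surely continuous on $[0,\infty)\times\mathbb T$. Let $\tau_R$ be the first time at which $v^R$ takes a value outside $(1/R,R)$. Then*

$$
\lim_{t\to0}\ \sup_{z\in\mathcal X_R}\mathbb P_z(\tau_R\le t)=0. \tag{5.1}
$$

*Proof.* Let $\zeta(0)=0$ and

$$
\mathrm d\zeta=\partial_y^2\zeta\,\mathrm dt+\Pi\big[-p_R(v^R)\mathrm dt+\sigma_R(v^R)\mathrm dW\big].
$$

The coefficients are bounded. The classical estimate for stochastic heat convolutions [27, Chapter 3] gives $\mathbb E\|\zeta\|_{\theta,1}\le C_R$, independently of $z$.

The pair $(v^R,q^R-\zeta)$ solves (3.5). By Proposition 4.2, it coincides with the Hölder solution of Proposition 3.3. Thus $z^R$ is continuous on a random initial interval. On the event $\|\zeta\|_{\theta,1}\le K$, with $K\ge\|z\|_{C^\theta}$, we have $|v^R(t)-v^R(0)|\le K't^{\theta/2}$ for $t\le T_0$.

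For each $t>0$, the law of $z^R(t)$ is absolutely continuous with respect to $\nu_R$. The stationary solution is continuous, so the Markov property gives continuity on $[t,\infty)\times\mathbb T$. This proves the first assertion. For (5.1), choose $K$ large and then $t$ small. ∎

By uniqueness, $z^R=z^{R'}$ on $[0,\tau_R]$ when $R\le R'$. These processes therefore define a solution of (1.3) up to $\tau=\sup_R\tau_R>0$. Any other solution solves the truncated system until it leaves $(1/R,R)$, so it agrees with this one and cannot outlive it.

The Markov property passes to the limit, with killing at $\tau$. We write

$$
\mathcal P_t(z,E)=\mathbb P_z\big(z(t)\in E,\ t<\tau\big).
$$

### 5.2. Regularity of the Markov semigroup

**Lemma 5.3.** *Let $t>0$.*

*(a) $\mathcal P_t(z,\cdot)\ll\nu$ for every $z\in\mathcal X$, and $\nu\mathcal P_t\le\nu$.*

*(b) The map $z\mapsto\mathcal P_t(z,\cdot)$ is continuous on $\mathcal X$ in total variation.*

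*(c) For every $z\in\mathcal X$, almost surely $v$ is bounded on $[0,\tau\wedge T)\times\mathbb T$ for all $T$.*

*Proof.* (a) We have

$$
\mathbb P_z(z(t)\in E,\ t<\tau_R)\le\mathcal P_t^R\big(z,E\cap\{1/R<v<R\}\big).
$$

If $\nu(E)=0$, the right side vanishes by (2.4) and Proposition 5.1. For any $E$, its integral against $\nu$ is at most $\nu_R(E)+d_{TV}(\nu,\nu_R)$. Letting $R\to\infty$ proves both statements.

(b) Add a cemetery state, so that total variation distances decrease in time. For $z,z'\in\mathcal X_R$ and $t'\le t$, the distance at time $t$ is at most

$$
2\sup_{\mathcal X_R}\mathbb P(\tau_R\le t')+d_{TV}\big(\mathcal P^R_{t'}(z,\cdot),\mathcal P^R_{t'}(z',\cdot)\big).
$$

Choose $t'$ small by (5.1), and then apply Proposition 4.3.

(c) The first bound in (3.1) is uniform in $R$, so

$$
\mathbb P_\nu\Big(\sup_{[0,\tau_R\wedge T)\times\mathbb T}v>K\Big)\le d_{TV}(\nu,\nu_R)+C/K .
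$$

Letting $R\to\infty$ and then $K\to\infty$ proves the claim for $\nu$-almost every $z$. For arbitrary $z$, apply the Markov property at time $t$ on $\{t<\tau\}$, use (a), and let $t\downarrow0$. ∎

**Proposition 5.4.** *The survival probability $S(z)=\mathbb P_z(\tau=\infty)$ is identically $0$ or identically $1$. In the second case $\nu$ is invariant, and $\mathcal P_t(z,\cdot)\to\nu$ in total variation for every $z$.*

*Proof.* Since $S=\mathcal P_1S$, the function $S$ is continuous. By martingale convergence, $S(z(n))\mathbf 1_{\{n<\tau\}}\to\mathbf 1_{\{\tau=\infty\}}$. Hence $\mathcal P_n(S^2)\to S$, and Lemma 5.3(a) gives $\int S\,d\nu\le\int S^2d\nu$. Thus $S\in\{0,1\}$ almost everywhere. As $\nu$ has full support and $\mathcal X$ is connected, $S$ is constant.

Suppose $S\equiv1$. Then $\nu\mathcal P_t\le\nu$ is an inequality between probability measures, so $\nu$ is invariant. For $Z=(z,z')$ put

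$$
\mathfrak d(Z)=\lim_{t\to\infty}d_{TV}\big(\mathcal P_t(z,\cdot),\mathcal P_t(z',\cdot)\big),\qquad Q=\mathcal P_1\otimes\mathcal P_1 .
$$

By Lemma 5.3(b), $\mathfrak d$ is continuous and $Q$ is continuous in total variation. Convexity gives $\mathfrak d\le Q\mathfrak d$, and hence $\mathfrak d^2\le Q(\mathfrak d^2)$.

Since $\nu\otimes\nu$ is invariant under $Q$, both inequalities are equalities almost everywhere, and by continuity everywhere. So $\mathfrak d$ equals $\mathfrak d(Z)$ almost surely under $Q(Z,\cdot)$. For nearby $Z$ and $Z'$, the measures $Q(Z,\cdot)$ and $Q(Z',\cdot)$ are not mutually singular. Therefore $\mathfrak d$ is locally constant. It vanishes on the diagonal, so $\mathfrak d\equiv0$. Integrating in $z'$ against $\nu$ gives the convergence. ∎

### 5.3. Proof of the main results

**Proof of Theorem 1.1.** The maximal solution was constructed in Section 5.1. If $\tau<\infty$, Lemma 5.3(c) shows that for large $R$ the exit at $\tau_R$ occurs through $1/R$. Hence $\inf v=0$.

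Proposition 5.4 gives the dichotomy and the convergence to $\nu$, which implies uniqueness of the invariant measure. The strong Feller property is Lemma 5.3(b).

It remains to treat the chain in alternative (1). By (2.4),

$$
\mathbb P_{\nu_R}(\tau_R\le T)\le\mathbb P_\nu(\tau_R\le T)+d_{TV}(\nu,\nu_R)\longrightarrow0 .
$$

From the same initial state, the original and truncated chains agree until some $v_j$ leaves $(1/R,R)$. By Proposition 5.1 and the Portmanteau theorem, the stationary truncated chain does so before $T$ with probability at most $\mathbb P_{\nu_R}(\tau_R\le T)+o(1)$ as $N\to\infty$. Together with (3.2) and Proposition 5.1, letting $N\to\infty$ and then $R\to\infty$ proves the convergence. ∎

**Proof of Theorem 1.2.** For global existence, by (2.4) and Proposition 5.4 it suffices to show that $\mathbb P_{\nu_R}(\tau_R\le T)\to0$ for each $T$. In Steps 1–3 we work with the stationary truncated solution.

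*Step 1: discretization.* Fix $\delta\in(0,\frac14)$, to be chosen below, and put $\varepsilon=1/R$ and $\ell=\varepsilon^{2+\delta}$. Let $h$ be an integer multiple of $\ell^2$ within a factor $2$ of $\varepsilon^{1-2\delta}$. We call the multiples of $\ell^2$ in $[0,T]$ *fine times*, and the multiples of $h$ in $[0,T]$ *coarse times*.

Apply (3.1) with $(2+\delta)\theta'>1$. With probability tending to one, $v<R$ on $[0,T]\times\mathbb T$ and, whenever $|y-y'|\le2\ell$,

$$
|v(t,y)-v(t',y')|\le
\begin{cases}\varepsilon&\text{if }|t-t'|\le\ell^2,\\ 1/4&\text{if }|t-t'|\le h.\end{cases} \tag{5.2}
$$

We restrict to this event. If $\tau_R\le T$, then $v(\tau_R,y_0)\le\varepsilon$ for some $y_0$. At the last fine time $t'\le\tau_R$ we then have

$$
v(t',y)\le2\varepsilon\qquad\text{for }|y-y_0|\le2\ell. \tag{5.3}
$$

*Step 2: $p\ge cv^{-\gamma}$ near $0$, with $\gamma>3$.* Take $\delta<\gamma-3$. For large $R$, $e_R(v)\ge c\varepsilon^{1-\gamma}$ whenever $v\le2\varepsilon$. A profile satisfying (5.3) therefore has

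$$
f_R\le C\exp\big(C\|v\|_{L^1}-c\,\varepsilon^{3+\delta-\gamma}\big).
$$

The set of such profiles has $\nu_R$-measure at most $C\exp(-c\varepsilon^{3+\delta-\gamma})$. A union bound over the $O(\ell^{-2})$ fine times proves the claim.

*Step 3: power laws with $\alpha>2$ and $\gamma\le3$.* Take $4\delta<\alpha-2$. We first discard two events.

If $\min v\le3\varepsilon$ at a coarse time, then $v(j\ell)\le4\varepsilon$ at that time for some integer $0\le j\le1/\ell$. By (2.1), $f_R\le C$ on $\{v\ge0\}$. Lemma 3.1 and (2.2) bound the probability of this event by

$$
Ch^{-1}\big(\ell^{-1}\varepsilon^3+e^{-R}\big)\le C\varepsilon^\delta .
$$

Under $\nu_R$, the potential $G=q+\Pi M_R(v)$ is Gaussian with a law independent of $R$. So the probability that $\|G\|_\infty>R$ at some fine time also tends to zero.

Suppose that neither event occurs and $\tau_R\le T$. Let $t$ be the last coarse time not exceeding $t'$. Then $\min v(t)>3\varepsilon$, and $v\ge\varepsilon$ on $[t,t']$. Since $\int v=1$, there is a point $y_1$ with $v(t,y_1)=1$.

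Fix a smooth $\varphi\ge0$ of integral one, supported in $[-1,1]$, and set $\varphi_j=\ell^{-1}\varphi((\cdot-j\ell)/\ell)$. Choose $\varphi_j$ and $\varphi_k$ supported within distance $2\ell$ of $y_0$ and $y_1$ respectively, and put $\psi=\varphi_j-\varphi_k$. By (5.2) and (5.3),

$$
\langle M(v(t))-M(v(t')),\psi\rangle\ge M(3\varepsilon)-M(2\varepsilon)-C\ge c\varepsilon^{-\alpha}.
$$

Since $\psi$ has mean zero and $q=G-\Pi M(v)$, for large $R$ we get

$$
\langle q(t')-q(t),\psi\rangle\ge c\varepsilon^{-\alpha}-4R\ge c'\varepsilon^{-\alpha}.
$$

On $[t,t']$, (5.2) gives $|\langle v,\psi''\rangle|\le C\varepsilon\ell^{-2}$, and also $|\langle p(v),\psi\rangle|\le C\varepsilon^{-3}$. The drift therefore contributes at most $C\varepsilon^{-2-4\delta}=o(\varepsilon^{-\alpha})$ to this increment. So the martingale $\int\langle\sigma_R(v)\psi,\mathrm dW\rangle$ increases by at least $c\varepsilon^{-\alpha}$, while its bracket increases by at most

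$$
Ch\ell^{-1}\varepsilon^{-1-\alpha}\le C\varepsilon^{-2-\alpha-3\delta}.
$$

For fixed $(t,t',j,k)$, the exponential martingale inequality bounds the probability of this by $\exp(-c\varepsilon^{2-\alpha+3\delta})$. The number of quadruples is polynomial in $R$, and $2-\alpha+3\delta<0$. This proves the claim.

*Step 4: collapse for $\gamma<3$ and $\alpha<2$.* By Lemma 3.1, $v(y)^{-k}$ is $\Gamma$-integrable on $\{\min v>0\}$ for $k<3$. Since $\gamma<3$ and $1+\alpha<3$,

$$
\int_{\{\min v>0\}}\int_{\mathbb T}\big(p(v)+m(v)+|M(v)|\big)\,dy\,d\Gamma<\infty. \tag{5.4}
$$

As $f$ is bounded, the same holds under $\nu$.

Suppose that alternative (1) holds, and consider the stationary solution. Let $(\phi_k)_{k\ge1}$ be a real orthonormal basis of mean-zero functions with $L\phi_k=\omega_k\phi_k$. Write $v_k=\langle v,\phi_k\rangle$ and $G_k=\langle G,\phi_k\rangle$, so that $\dot v_k=-\omega_kG_k$.

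Let $\Psi(v_1,\dots,v_n)$ be smooth and bounded with bounded derivatives. Apply Itô's formula to $\langle q,\phi_1\rangle\Psi$. By (5.4) and the independence of $G$ and $v$ under $\nu$, all terms are integrable and the stochastic integral is a square integrable martingale. Stationarity gives

$$
\mathbb E_\nu[\Psi\,b]=\sum_{k\le n}\omega_k\,\mathbb E_\nu\big[\langle q,\phi_1\rangle\,G_k\,\partial_k\Psi\big],\qquad b=\kappa\omega_1v_1-\langle p(v),\phi_1\rangle .
$$

Now $\langle q,\phi_1\rangle=G_1-\langle M(v),\phi_1\rangle$, and the $G_k$ are centered with $\mathbb E\,G_jG_k=\Theta\delta_{jk}/\omega_k$. Hence

$$
\mathbb E_\nu[\Psi\,b]=\Theta\,\mathbb E_\nu[\partial_1\Psi]. \tag{5.5}
$$

Decompose $v=w+x\phi_1$, with $x=v_1$. Under $\Gamma$, the variables $w$ and $x$ are independent. Under $\nu$, the conditional density of $x$ given $w$ is proportional to

$$
\varrho_w(x)=e^{-\kappa\omega_1x^2/(2\Theta)}f(w+x\phi_1).
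$$

In (5.5), take $\Psi$ to be a product of a function of $x$ from a countable dense family of test functions and an arbitrary test function of $v_2,\dots,v_n$. We find that, for almost every $w$,

$$
\Theta\,\varrho_w'=-b\,\varrho_w\in L^1(\mathbb R)
$$

in distributions on the whole line. Thus $\varrho_w$ has a continuous version.

On the other hand, $\varrho_w$ vanishes outside $I_w=\{x:\min(w+x\phi_1)>0\}$. This is a bounded open interval, and it is nonempty for a set of $w$ of positive probability. On $I_w$ we have $(\log\varrho_w)'=-b/\Theta$. By (5.4) and Fubini's theorem, $b\in L^1(I_w)$ for almost every $w$. So $\varrho_w$ is bounded away from zero on $I_w$, and it jumps at both endpoints.

This contradiction excludes alternative (1). By Theorem 1.1, alternative (2) holds. ∎
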